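\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,stmaryrd,mathrsfs,bm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\de}{\partial}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\mass}{\mathbf M}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bG}{\mathbf G}
\newcommand{\be}{\mathbf e}
\newcommand{\bh}{\mathbf h}
\newcommand{\p}{\mathbf p}
\newcommand{\gB}{\mathfrak B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cE}{\mathcal E}
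\newcommand{\sR}{\mathscr R}
\newcommand{\etaa}{\bm\eta}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}

\title[Isolated singularities of $2$-dimensional currents]{A short proof that $2$-dimensional almost minimal currents have isolated singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a new proof of the theorem of Chang and De Lellis--Spadaro--Spolaor that the interior singularities of a $2$-dimensional integral current are isolated, if the current is area minimizing in a Riemannian manifold, semicalibrated, or the link of an area-minimizing cone. The branched center manifold and the decay of the frequency function are replaced by a linear correction of a $C^2$ graph and one Carleman inequality. Almgren's strong approximation theorem is not needed.
\end{abstract}

\maketitle

Chang \cite{Chang}, starting from Almgren's theory \cite{Alm}, showed that a $2$-dimensional area-minimizing current has only isolated interior singularities. Rivi\`ere and Tian \cite{RT} and Bellettini and Rivi\`ere \cite{BR} treated pseudoholomorphic and special Legendrian cycles by methods specific to those classes. De Lellis, Spadaro and Spolaor \cite{DSS1,DSS2,DSS3,DSS4} supplied the construction that Chang had only outlined, and extended his theorem to the following setting.

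\begin{definition}\label{d:classes}
Let $\Sigma\subset\R^N$ be a submanifold and $T$ a $2$-dimensional integral current supported in $\Sigma$. We consider three situations.
\begin{itemize}
\item[(a)] For some open $U\supset\spt T$, we have $\mass(T)\le\mass(T+\de V)$ whenever $V$ is an integral $3$-current with compact support in $\Sigma\cap U$.
\item[(b)] There is a $2$-form $\omega$ on $\Sigma$, of comass at most $1$, with $\omega(\vec T)=1$ $\|T\|$-a.e.
\item[(c)] $\Sigma$ is a round sphere, and the cone over $T$ with vertex at its center minimizes area in $\R^N$.
\end{itemize}
\end{definition}

A point of $\spt T\setminus\spt\de T$ is regular if, near it, $T$ is an integer multiple of an embedded surface. The other points of $\spt T\setminus\spt\de T$ form ${\rm Sing}(T)$.

\begin{theorem}\label{t:main}
Let $T$ be as in Definition \ref{d:classes}, with $\Sigma$ of class $C^{3,\eps_0}$ and, in case (b), $\omega$ of class $C^{2,\eps_0}$, for some $\eps_0\in\,]0,1[$. Then ${\rm Sing}(T)$ is discrete.
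\end{theorem}

The only earlier proof in this generality that we know has three stages after the uniqueness of tangent cones \cite{DSS1}. These are a strong Lipschitz approximation \cite{DS3,DSS2}, a branched center manifold with a normal approximation on it \cite{DSS3}, and a frequency analysis with a rate of convergence \cite{DSS4}. We keep \cite{DSS1} and use none of these stages. Four observations make this possible.
\begin{itemize}
\item If we measure heights vertically from a graph and split a $2$-form off the area integrand, the graph has to be controlled only in $C^2$. No normal bundle or conformal parametrization appears.
\item In dimension two, filling in the slices of the current gives the superlinear error bounds directly.
\item The reference graph can be chosen by orders of vanishing, with no stopping-time construction. A local linear correction raises the order of its mean curvature error. If the height follows suit every time, a Carleman inequality shows that the current is itself a graph.
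\item Otherwise the blow-ups are homogeneous and have several sheets. A Wronskian keeps these sheets apart at all small scales, so no rate of convergence is required and the induction carries no quantitative hypotheses.
\end{itemize}
We do not recover the power rate of convergence to the blow-up that is also proved in \cite{DSS4}.

Many ingredients have precedents. The plan of subtracting the average, blowing up and passing to a covering is that of Almgren, Chang and \cite{DSS4}. From \cite{DSS4} we also take the radial interpolation in case (c) and the use of a lower mass bound to locate the support. Approximation by solutions of the Jacobi equation at successive scales is due to Brena, De Lellis and Franceschini \cite{BDF}. A reference surface glued from local fits which agree to higher order is used in \cite{OAI}, and this is the closest precedent for Lemma \ref{l:correct}. Brena and Decio \cite{BD} proved unique continuation relative to a fixed minimal surface. Halavati and Spolaor \cite{HaS} derived Carleman inequalities for $Q$-valued maps from inner and outer variations, and our variable-coefficient vector field is that of Garofalo and Lin \cite{GL}. Gehring-type arguments (see \cite{GM}) were applied to the excess in \cite{DS3,HS}. Section \ref{s:bu} uses a three-annulus argument in the manner of Simon \cite{Sim2}. Krummel and Wickramasekera \cite{KW} have shown, in all dimensions, that center manifolds can be avoided at branch points of planar frequency other than $2$; they retain them for the remaining case and for the finer asymptotics at integer frequencies.

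\section{Preliminaries and the main induction statement}

\subsection{Notation and quoted results}
We write $(x,y)\in\R^2\times\R^n$ and $\p(x,y)=x$. The symbols $B_r$, $\bB_r$ and $\bC_r=B_r\times\R^n$ denote disks, balls and cylinders. For $Q$-valued maps we follow \cite{DS1,DS2}: $\etaa\circ f$ is the average of $f$ and $\bG_f$ is its graph. If $S$ has no boundary in a cylinder and projects onto its base with multiplicity $Q$, we set
\[
\xi_0=e_1\wedge e_2,\qquad b=|\vec S-\xi_0|,\qquad
\be_S=\p_\sharp\|S\|-Q\,dx=\tfrac12\,\p_\sharp(b^2\|S\|).
\]
Besides standard facts on currents \cite{Fed,Sim} and linear elliptic estimates, we use the following results. Numbers refer to the arXiv versions.

\smallskip
\noindent{\bf (A)} (\cite[Theorem 3.1, Corollary 3.2]{DSS1}, extending \cite{Wh}.) Near $p\in\spt T\setminus\spt\de T$, the current $T$ is a finite sum of boundaryless currents $T^j$ whose supports meet pairwise only at $p$. Each $T^j$ has a unique tangent cone $Q_j\cur{\pi_j}$ at $p$, where $\pi_j$ is a plane and $Q_j\geq1$. For some $\gamma\in\,]0,1]$, all $p'\in\spt T^j$ satisfy ${\rm dist}(p'-p,\pi_j)\le C|p'-p|^{1+\gamma}$.

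\smallskip
\noindent{\bf (B)} (\cite[Proposition 2.2]{DS3}; no minimality is involved.) Let $S$ be an integral current without boundary in $\bC_4$, with $\p_\sharp S=Q\cur{B_4}$, and let $16\,\be_S(B_4)/\pi<\lambda<1$. There is a $Q$-valued map $f$ on $B_3$ with $\Lip f\le C\lambda^{1/2}$ such that $\bG_f=S$ over the set where the non-centered maximal function of $\be_S$ in $B_4$ is less than $\lambda$.

\smallskip
\noindent{\bf (C)} The space of $Q$-points has a bi-Lipschitz Euclidean embedding $\bm\xi$, with a Lipschitz retraction $\bm\rho$ onto its image \cite[Theorem 2.1]{DS1}. A $W^{1,2}$ map on a disk is an $L^2$ limit of Lipschitz maps, with $L^2$ convergence of $|Df|$ \cite[Lemma 3.5]{DS3}. Dir-minimizers are stationary for inner and outer variations \cite[Proposition 3.1]{DS1}. In dimension two, off a countable set, they are locally superpositions of harmonic functions any two of which are identical or nowhere equal \cite[Theorem 0.11]{DS1}.

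\subsection{Charts and ends}
Fix $p$ and one of the currents $T^j$ in (A), and call it $T$. Write $\Sigma$ as a graph over $T_p\Sigma=\R^2\times\R^n$, with $p=0$ and $\pi_j=\R^2\times\{0\}$. In this chart the metric $g$ is $C^{2,\eps_0}$, and $g(0)$ is Euclidean. In case (b) we replace $\omega$ by $\omega-\omega(0)$; in the other cases we set $\omega=0$. Put
\[
\cF(V)=\mass_g(V)-V(\omega).
\]
By \emph{rescaling} we mean dilating by a factor larger than $1$ and then discarding what lies over $\{|x|\ge1\}$. Given any $\sigma>0$, after rescaling we have, on $\{|x|,|y|<2\}$,
\begin{equation}\label{e:small}
\|g-g(0)\|_{C^{2,\eps_0}}+\|\omega\|_{C^{2,\eps_0}}\le\sigma,
\end{equation}
and in case (c) the sphere has radius at least $1/\sigma$.

A \emph{piece} of $T$ over a disk $D$ is the restriction of $T$ to a relatively open and closed subset of $\spt T\cap(D\times\R^n)$. Since a piece can be modified without touching the rest of $T$, it is stationary for $\cF$. In cases (a) and (b) it minimizes $\cF$ under the addition of compactly supported cycles. In case (c) the cone over it is minimizing. In all cases its generalized mean curvature is bounded. The monotonicity formula then gives a constant $C_0$, invariant under rescaling, such that
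\begin{equation}\label{e:mass}
C_0^{-1}\rho^2\le\|V\|(\bB_\rho(p'))\le C_0\rho^2
\end{equation}
for every piece $V$. The upper bound holds for all balls, and the lower bound holds when $p'\in\spt V$, $\rho\le1$ and $\bB_\rho(p')\subset D\times\R^n$.

For an integer $q\ge1$, let $\gB_r$ be the connected $q$-fold covering of $\{0<|x|<r\}$. On it we use the local coordinate $x$ and the global coordinates $t=-\log|x|$, $\theta\in\R/2\pi q\mathbb Z$.

\begin{definition}\label{d:end}
An \emph{end of multiplicity $Q\ge1$} is a current $E$ on $\gB_r\times\R^n$, for some $q$ and $r$, which is a piece of $T$ over every disk, projects onto $\gB_r$ with multiplicity $Q$, and is supported in $\{|y|\le C|x|^{1+\gamma}\}$ for some $C$.
\end{definition}

\subsection{The inductive statement}
\begin{theorem}\label{t:ind}
Let $E$ be an end of multiplicity $Q$. Over $\gB_r$, for $r$ small, one of the following holds.
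\begin{itemize}
\item[(I)] $E=Q\,\bG_u$ for a single-valued $u\in C^{3,\eps_0}_{\rm loc}$.
\item[(II)] The lift of $E$ to a finite covering is the sum of at least two ends with pairwise disjoint supports.
\end{itemize}
\end{theorem}

\subsection{Proof of Theorem \ref{t:main}}
Multiplicities add up in (II). By induction on $Q$, every end is therefore regular at all points of its support over a sufficiently small $\gB_r$. By (A) and the constancy theorem, each $T^j$ is an end with $q=1$ away from the origin. The supports of the $T^j$ meet only at $p$, so $T$ is regular in a punctured neighborhood of $p$.\qed

\section{The reference graph and the blow-up theorem}

Fix an end $E$, rescaled so that it is defined over $\gB_1$, and set $\kappa=\eps_0/2$. Constants may depend on $n,q,Q,\eps_0,\gamma,C_0$. For functions on $\gB_1$ put
\[
\|w\|_{k,\tau}=\|e^{(1+\tau)t}w\|_{C^{k,\kappa}},
\]
where the H\"older norm is taken in the variables $(t,\theta)$. A map $u:\gB_1\to\R^n$ is \emph{admissible} if $\|u\|_{2,\gamma}\le\eps_*$. The small constant $\eps_*$ is fixed in Section \ref{s:carleman}, and we always assume \eqref{e:small} with $\sigma\le\eps_*$.

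Write $\cF(\bG_u)=\int L(x,u,Du)\,dx$ and let
\begin{equation}\label{e:R}
\sR(u)=L_y-\dv L_p=-\mathscr A(x,u,Du)D^2u+\mathscr B(x,u,Du)
\end{equation}
be the Euler--Lagrange operator. Here $\mathscr A\in C^{2,\eps_0}$ and $\mathscr B\in C^{1,\eps_0}$.

Given $u$, we \emph{flatten} $E$: we denote by $S$ its image under $(x,y)\mapsto(x,y-u(x))$. In integrals and estimates on $S$, the variable $y$ is thus the height above the graph of $u$. We set $\mu=|x|^{-2}\|S\|$ and define the \emph{average} $v$ of $S$ by
\[
Q\int\ph\,v\,dx=S(\ph(x)\,y\,dx^1\wedge dx^2).
\]
Replacing $u$ by $u+w$ replaces $v$ by $v-w$. Theorem \ref{t:ind} is the combination of the next two statements.

\begin{theorem}[Reference graph]\label{t:ref}
Suppose that (I) fails for every $r$. After rescaling there are an admissible $u$, exponents $\beta>\beta'>1+\gamma$ and a constant $C$ such that
\begin{equation}\label{e:ref}
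|x|^2|\sR(u)|\le C|x|^\beta,\qquad
\int_{k<t<k+1}|v|\,dt\,d\theta\le Ce^{-\beta k}\quad\forall k\in\mathbb N,\qquad
\int e^{2\beta't}|y|^2\,d\mu=\infty .
\end{equation}
\end{theorem}

\begin{theorem}[Blow-up]\label{t:bu}
If an admissible $u$ satisfies \eqref{e:ref}, with $\beta>\beta'>1+\gamma$, then (II) holds.
\end{theorem}

Sections \ref{s:local} and \ref{s:var} contain estimates on a single disk. Section \ref{s:carleman} sums them into a Carleman inequality. Theorem \ref{t:ref} is proved in Section \ref{s:ref} and Theorem \ref{t:bu} in Section \ref{s:bu}.

\section{Almost minimizing property and local estimates}\label{s:local}

\begin{assumption}\label{a:local}
$S$ is a dilated piece of $T$ over $B_8$, flattened by $u$, with $\p_\sharp S=Q\cur{B_8}$. We write $\sR=\sR(u)$. For numbers $0<\eps_1,m\le\eps\le\bar\eps$, where $\bar\eps$ is a small constant, we have
\begin{gather*}
\|g-{\rm Id}\|_0+\|\omega\|_0+\|Du\|_0\le\eps,\qquad
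\|Dg\|_{C^{1,\eps_0}}+\|D\omega\|_{C^{1,\eps_0}}+\|D^2u\|_{C^\kappa}\le\eps_1,\\
\spt S\subset\{|y|\le m\},\qquad\|\sR\|_0\le m .
\end{gather*}
The norms of $g$ and $\omega$ are taken within vertical distance $1$ of the graph of $u$. In case (c) the sphere has radius $R_0\ge1/\eps$.
\end{assumption}

This situation arises as follows. Let $u$ be admissible, $\Lambda\ge2$, $t(x_0)\ge1/(2\Lambda)$ and $\rho=|x_0|/(100\Lambda)$. Let
\begin{equation}\label{e:M}
M=\sup|y|+\rho^2\sup|\sR(u)|,
\end{equation}
the suprema being taken over $B_{8\rho}(x_0)$. If $M/\rho$ is small, then dilating by $1/\rho$ gives Assumption \ref{a:local} with
\begin{equation}\label{e:scaling}
m=M/\rho,\qquad\eps_1=C\eps_*|x_0|^\gamma/\Lambda,\qquad\eps=C\eps_*|x_0|^\gamma+m .
\end{equation}
One may replace $M$ by any larger number for which $M/\rho$ is still small.

\begin{proposition}[Almost minimality]\label{p:amin}
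Let $B_{2\rho}(x_0)\subset B_8$. Suppose that $S'-S$ is an integral cycle supported in $\bar B_\rho(x_0)\times\{|y|\le m\}$. Then, all disks being centered at $x_0$,
\begin{equation}\label{e:amin}
\be_S(\bar B_\rho)\le(1+C\eps)\,\be_{S'}(\bar B_\rho)+C\eps\,\be_S(B_{2\rho})+C(\eps m+\|\sR\|_0)\,\rho\min\{m,\rho\}.
\end{equation}
\end{proposition}

\begin{proposition}[Approximation]\label{p:approx}
There is $\delta\in\,]0,\min\{\kappa,1/8\}]$ such that
\begin{equation}\label{e:tilt}
\int_{\bC_7}b^2\,d\|S\|\le Cm^2,\qquad\int_{\bC_3}b^3\,d\|S\|\le Cm^{2+\delta}.
\end{equation}
There is a $Q$-valued map $f$ on $B_3$ with
\begin{equation}\label{e:f}
\Lip f\le Cm^\delta,\qquad\|f\|_{W^{1,2}(B_3)}+\|f\|_{C^{0,\delta}(B_2)}\le Cm,\qquad\|S-\bG_f\|(\bC_3)\le Cm^{2+\delta}.
\end{equation}
Over $B_1$, each of $\spt S$ and $\spt\bG_f$ lies within $Cm^{1+\delta/2}$ of the other. Moreover
\begin{equation}\label{e:sup}
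\sup_{\spt S\cap\bC_4}|y|^2\le C\int_{\bC_8}|y|^2\,d\|S\|+C\|\sR\|_0^2 .
\end{equation}
\end{proposition}

\begin{proposition}[Compactness]\label{p:compact}
Let $S_k$ satisfy Assumption \ref{a:local} with $\eps\to0$ and $\|\sR_k\|_0/m_k\to0$. Along a subsequence, $f_k/m_k$ converges uniformly on $B_2$ to a map $f_\infty$ which is Dir-minimizing in $B_1$. Over $B_1$, after division of $y$ by $m_k$, the supports converge to the graph of $f_\infty$, the measures $\p_\sharp(|y|^2\|S_k\|)$ converge to $|f_\infty|^2dx$, and the averages converge in $L^1$ to $\etaa\circ f_\infty$.
\end{proposition}

\subsection{Splitting the integrand}
Let $G$ and $\tilde\omega$ be the pullbacks of $g$ and $\omega$ by $(x,y)\mapsto(x,u(x)+y)$. For a $2$-vector $\xi$ set
\[
W(\xi)=|\xi|_G-\frac{\langle\xi,\xi_0\rangle_G}{|\xi_0|_G},\qquad
\Theta(\xi)=\frac{\langle\xi,\xi_0\rangle_G}{|\xi_0|_G}-\tilde\omega(\xi).
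\]
Then $\Theta$ is a $C^1$ form, and in flattened coordinates
\begin{equation}\label{e:split}
\cF(S)=\int W(\vec S)\,d\|S\|+S(\Theta).
\end{equation}
Whatever $G$ is, $W$ vanishes to second order at $\xi_0$. Hence
\begin{equation}\label{e:W}
|W(\vec S)-\tfrac12b^2|\le C\eps b^2,\qquad|(D_{(x,y)}W)(\vec S)|\le C\eps_1b^2 .
\end{equation}
For the same reason, $W$ does not contribute to the first variation of $\cF$ at a horizontal plane. Such a plane is the flattened graph of $u+y$, with $y$ constant. Therefore
\begin{equation}\label{e:dTheta}
d\Theta=\sum_l\big(\sR_l+O(\eps_1|y|)\big)\,dy^l\wedge dx^1\wedge dx^2+\Theta',
\end{equation}
where each term of $\Theta'$ contains at least two $dy$'s and has a coefficient of size $O(\eps_1)$. We have used that $|\sR(u+y)-\sR(u)|\le C\eps_1|y|$, by \eqref{e:R}.

\subsection{Proof of Proposition \ref{p:amin}}
A compactly supported $2$-cycle $V$ has $\p_\sharp V=0$. The homotopy $(x,sy)$, $0\le s\le1$, thus gives $V(\Theta)=V(\hat\Theta)$ for a form $\hat\Theta$ which, by \eqref{e:dTheta}, satisfies
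\begin{equation}\label{e:prim}
|\hat\Theta(\xi)|\le C|y|\big((\|\sR\|_0+\eps|y|)|\xi|+\eps|\xi-(\xi\cdot\xi_0)\xi_0|\big).
\end{equation}
Since $2|y|b\le|y|^2+b^2$, we get
\[
|(S'-S)(\Theta)|\le C(\eps m+\|\sR\|_0)m\rho^2+C\eps(\be_S+\be_{S'})(\bar B_\rho).
\]
In cases (a) and (b) we have $\cF(S)\le\cF(S')$, and \eqref{e:amin} follows from \eqref{e:split} and \eqref{e:W}. In case (c) the same argument applies once we prove
\begin{equation}\label{e:conegoal}
\mass_G(S)-\mass_G(S')\le C\eps(\be_S+\be_{S'})(B_{2\rho})+C\eps m\rho\min\{m,\rho\}.
\end{equation}
For this purpose we restrict $S$ and $S'$ to $\bC_{2\rho}$.

Suppose first that $\rho\le m$. The homotopy above fills $S'-S$, inside the sphere, with mass at most $Cm(\rho^2+(\be_S+\be_{S'})(\bar B_\rho))$. The cone over $S'$ together with this filling competes with the cone over $S$. The mass of a cone is $R_0/3$ times the mass of its link, so \eqref{e:conegoal} follows.

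Suppose now that $\rho\ge m$. Take a cutoff $\chi$ equal to $1$ on $B_\rho$, supported in $B_{2\rho}$, with $|D\chi|\le C/\rho$. Let $\Phi_s(x,y)=(x,(1-s\chi(x))y)$. Then $(\Phi_1)_\sharp S=(\Phi_1)_\sharp S'$. Set $\Xi=(\be_S+\be_{S'})(B_{2\rho})+m^2$. For $V\in\{S,S'\}$ we have $W(D\Phi_s\vec V)\le C(b^2+m^2/\rho^2)$. By \eqref{e:split}, and \eqref{e:prim} applied to the cycle $(\Phi_s)_\sharp V-S$,
\begin{equation}\label{e:path}
\int|D\Phi_s\vec V|_G\,d\|V\|\le\mass_G(S)+C\,\Xi\qquad\forall s\in[0,1].
\end{equation}

Parametrize the cone as $\{rp':0\le r\le1,\ p'\in\Sigma\}$ and let $\lambda=\rho/R_0$. We modify the cone over $S$ by prescribing its section at each $r$. On $[\frac14,\frac14+\lambda]$ the section is $(\Phi_s)_\sharp S$, with $s$ increasing linearly from $0$ to $1$. On the next interval of length $\lambda$ it is $(\Phi_s)_\sharp S'$, with $s$ returning to $0$. It then stays equal to $S'$ up to $r=\frac34-2\lambda$, and goes back to $S$ by the reverse path. The resulting current has the same boundary as the cone over $S$.

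The velocity $\de_r\Phi_s$ is orthogonal to the radial direction and has size at most $Cm/\lambda=CR_0m/\rho$. On the four transition intervals the mass element is therefore at most
\[
R_0r^2\,(1+Cm^2/\rho^2)\,|D\Phi_s\vec V|_G\,d\|V\|\,dr .
\]
By \eqref{e:path}, these intervals add at most $CR_0\lambda\Xi$ to the mass. The middle interval adds $cR_0(\mass_G(S')-\mass_G(S))$, with $c$ bounded away from $0$. Minimality gives $\mass_G(S)-\mass_G(S')\le C\lambda\Xi\le C\eps\rho\,\Xi$, which is \eqref{e:conegoal}.\qed

\subsection{Proof of Proposition \ref{p:approx}}
Write $\be=\be_S$.

\medskip\noindent{\bf Step 1: filling a slice.}
Let $B_{4\rho}(x_0)\subset B_8$ and $\vartheta\in\,]0,1[$, and translate so that $x_0=0$. By slicing we can choose $r\in\,]\rho,2\rho[$ such that the integral cycle $Z=\langle S,|x|,r\rangle$ satisfies
\[
z:=\mass(Z)-2\pi Qr\le\frac3\rho\,\be(B_{2\rho}\setminus B_\rho),\qquad
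\int|\dot y|\,d\|Z\|\le\frac C\rho\int_{\bC_{2\rho}}b\,d\|S\| .
\]
Here the dot denotes the derivative with respect to arc length. Since $\p_\sharp Z=Q\,\de\cur{B_r}$, we also have $\int|\dot y|^2d\|Z\|\le2z$.

Decompose $Z$ into closed Lipschitz curves $Z_i$ whose masses add up \cite[4.2.25]{Fed}, and let $q_i$ be the winding number of $\p_\sharp Z_i$. Given points $c_i\in\R^n$ with $|c_i|\le m$, fill $Z_i$ by the homotopy
\[
(s,x,y)\mapsto\big(sx,\ c_i+\phi(s)(y-c_i)\big),\qquad\phi(s)=\big(1-(1-s)/\vartheta\big)_+\le s .
\]
The part with $s\le1-\vartheta$ is the current $\sum_iq_i\cur{B_{(1-\vartheta)r}\times\{c_i\}}$. It has no excess if all the $c_i$ vanish. It also has no excess if $z<4\pi r$, because then $\sum|q_i|<Q+2$ and so every $q_i\ge0$. For $s>1-\vartheta$ the Jacobian is at most $s\,(r+|y-c_i|^2/(2\vartheta^2r))$. In both situations \eqref{e:amin} gives
\begin{equation}\label{e:slice}
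\be(B_\rho)\le C\vartheta\rho z+\frac C{\vartheta\rho}\sum_i\int|y-c_i|^2d\|Z_i\|+C\eps\,\be(B_{4\rho})+Cm\rho\min\{m,\rho\}.
\end{equation}

Take first $c_i=0$. We obtain
\begin{equation}\label{e:cacc}
\be(B_\rho)\le C(\vartheta+\eps)\,\be(B_{4\rho})+C\vartheta^{-2}m^2 .
\end{equation}
Indeed, this follows from \eqref{e:slice} if $\rho\ge m/\vartheta$, and from the upper bound in \eqref{e:mass} otherwise.

Next suppose that $\be(B_{2\rho})\le\rho^2$, so that $z\le3\rho$. Let $c_i$ be a value of $y$ on $Z_i$. Then $|y-c_i|\le\int|\dot y|\,d\|Z\|\le C(\rho z)^{1/2}$ on $Z_i$. Using the two bounds for $\int|\dot y|\,d\|Z\|$ in turn, we obtain
\begin{align}
\be(B_\rho)&\le C\,\be(B_{2\rho}\setminus B_\rho)+C\eps\,\be(B_{4\rho})+Cm^2\rho,\label{e:hole}\\
\be(B_\rho)&\le C(\vartheta+\eps)\,\be(B_{4\rho})+\frac C{\vartheta\rho^2}\Big(\int_{\bC_{2\rho}}b\,d\|S\|\Big)^2+Cm\rho^2.\label{e:RH}
\end{align}

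\medskip\noindent{\bf Step 2: energy and Morrey bounds.}
Let $e^*$ be the supremum of $\be(B_\rho(x))$ over the disks with $B_{8\rho}(x)\subset B_8$. It is finite. Covering $B_{4\rho}(x)$ by disks of radius $\rho/2$ gives $\be(B_{4\rho}(x))\le Ce^*$. For $\vartheta$ and $\bar\eps$ small, \eqref{e:cacc} then yields $e^*\le Cm^2$. This proves the first estimate in \eqref{e:tilt}.

In particular \eqref{e:hole} applies for $x\in B_4$ and $Cm\le\rho\le\frac12$. Filling the hole gives $\be(B_\rho)\le\vartheta_0\,\be(B_{4\rho})+Cm^2\rho$ with a constant $\vartheta_0<1$. By iteration there is $\delta_1>0$ such that
\begin{equation}\label{e:morrey}
\be(B_\rho(x))\le Cm^2\rho^{2\delta_1}\qquad\text{for }x\in B_4,\ m\le\rho\le1 .
\end{equation}

\medskip\noindent{\bf Step 3: the set of large tilt.}
Put $A_r(s)=\int_{\bC_r\cap\{b\ge s\}}b^2\,d\|S\|$. We claim that, for a large constant $K$,
\begin{equation}\label{e:levels}
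A_r(Ks)\le C\big(A_{r+\sqrt m}(s/K)-A_{r+\sqrt m}(Ks)\big)\qquad\text{for }r\le6,\ m^{1/4}\le s\le m^{1/8}.
\end{equation}
By Lebesgue differentiation, $\|S\|$-a.e.\ point $(x,y)\in\bC_r$ with $b\ge Ks$ satisfies $\liminf_{\rho\to0}\rho^{-2}\be(B_\rho(x))>s^2$. As $\be(B_7)\le Cm^2$, we can choose $\rho\le Cm/s$ with
\[
\be(B_\rho(x))\ge s^2\rho^2,\qquad\be(B_{\rho'}(x))\le s^2\rho'^2\quad\text{for }2\rho\le\rho'\le1 .
\]
Apply \eqref{e:RH} with a small fixed $\vartheta$. Since $m\le s^4$, the first and last terms on its right side are absorbed, and $\int_{\bC_{2\rho}(x)}b\,d\|S\|\ge cs\rho^2$. The sets $\{b<s/K\}$ and $\{b\ge Ks\}$ contribute at most $Cs\rho^2/K$ to this integral. So, for $K$ large and fixed,
\[
\int_{\bC_{2\rho}(x)\cap\{s/K\le b<Ks\}}b^2\,d\|S\|\ge c's^2\rho^2\ge c''\,\be(B_{10\rho}(x)).
\]
Vitali's covering lemma gives \eqref{e:levels}.

It follows that $A_r(Ks)\le\frac C{C+1}A_{r+\sqrt m}(s/K)$. We can iterate this about $c|\log m|$ times, and conclude that
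\begin{equation}\label{e:superlinear}
A_5(m^{1/8})\le Cm^{2+\delta_2}\qquad\text{for some }\delta_2>0.
\end{equation}
Set $\delta=\min\{\delta_1,\delta_2/3,\kappa,1/8\}$. The second estimate in \eqref{e:tilt} follows by separating $b<m^{1/8}$ from $b\ge m^{1/8}$.

\medskip\noindent{\bf Step 4: the map $f$.}
Let $s=m^\delta$ and $\bar\be=\p_\sharp(\mathbf 1_{\{b\ge s\}}b^2\|S\|)$. Then $\be\le Qs^2dx+\bar\be$, and $\bar\be(B_4)\le Cm^{2+3\delta}$ by \eqref{e:superlinear}. Apply (B) with $\lambda=2Qs^2$, and truncate the values of $f$ to $\{|y|\le m\}$. By the weak $L^1$ bound for the maximal function of $\bar\be$, the exceptional set has measure at most $Cm^{2+\delta}$. The masses of $S$ and $\bG_f$ over it obey the same bound. This gives the first and last estimates in \eqref{e:f}. Expanding the area of the graph, we also get
\begin{equation}\label{e:taylor}
\be(A)=\frac12\int_A|Df|^2+O(m^{2+\delta})\qquad\text{for Borel sets }A\subset B_3,
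\end{equation}
and hence the $W^{1,2}$ bound.

For $x\in B_2$ we have $\int_{B_\rho(x)}|Df|^2\le Cm^2\rho^{2\delta}$. For $\rho\le m$ this follows from the Lipschitz bound. For $m\le\rho\le1$ it follows from \eqref{e:morrey}, because the exceptional set contributes at most $Cm^{2+3\delta}$. Morrey's lemma for $\bm\xi\circ f$ gives the H\"older bound.

If a point of $\spt S\cap\bC_1$ is at distance $d$ from $\spt\bG_f$, then \eqref{e:mass} gives $d^2\le C\|S-\bG_f\|(\bC_3)\le Cm^{2+\delta}$. The same argument applies with the two currents exchanged.

\medskip\noindent{\bf Step 5: the bound \eqref{e:sup}.}
Let $(\bar x,\bar y)$ maximize $(7-|x|)|y|$ on $\spt S\cap\bar\bC_7$, and let $\rho=(7-|\bar x|)/16$. We may assume that the maximum is positive. Over $B_{8\rho}(\bar x)$ we have $|y|\le2|\bar y|$. It suffices to show that $\int|y|^2d\|S\|\ge c\rho^2|\bar y|^2$ when $|\bar y|\ge\|\sR\|_0$.

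If $m':=2|\bar y|/\rho\le\bar\eps$, dilate by $1/\rho$ and apply Step 4 with $m'$ in place of $m$. The resulting map has $|f|\ge m'/4$ on a disk of fixed radius, and the claim follows. If $m'>\bar\eps$, then $|y|\ge|\bar y|/2$ on $\bB_{\bar\eps\rho/4}(\bar x,\bar y)$, and the claim follows from \eqref{e:mass}.\qed

\subsection{Proof of Proposition \ref{p:compact}}
Only the minimality of $f_\infty$ is not immediate from Proposition \ref{p:approx}. Let $\hat f_k=f_k/m_k$, and let $h\in W^{1,2}(B_2)$ agree with $f_\infty$ outside $B_1$. Along a subsequence, $|D\hat f_k|^2dx$ converges to a measure $\nu$. Choose $r\in\,]1,\frac32[$ with $\nu(\de B_r)=0$, a small $d>0$, and set $A=\bar B_{r+d}\setminus B_r$.

Let $\tilde h$ be a Lipschitz approximation of $h$, as in (C). Let $\chi$ be $0$ on $B_r$ and $1$ outside $B_{r+d/2}$, with $|D\chi|\le C/d$. Define
\[
h_k=\bm\xi^{-1}\circ\bm\rho\big((1-\chi)\,\bm\xi\circ\tilde h+\chi\,\bm\xi\circ\hat f_k\big),\qquad S_k'=S_k+\bG_{m_kh_k}-\bG_{f_k}.
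\]
The last two graphs cancel outside $\bC_{r+d/2}$. The excess of a $2$-dimensional graph is at most half its Dirichlet energy. So \eqref{e:amin}, applied with a fixed multiple of $m_k$ as height bound, together with \eqref{e:f} and \eqref{e:taylor}, gives
\[
\int_{B_{r+d}}|D\hat f_k|^2\le\int_{B_r}|D\tilde h|^2+C\int_A\big(|D\tilde h|^2+|D\hat f_k|^2+d^{-2}\mathcal G(\tilde h,\hat f_k)^2\big)+o(1).
\]
Let $k\to\infty$, then $\tilde h\to h$, and finally $d\to0$. By lower semicontinuity, $\int_{B_r}|Df_\infty|^2\le\int_{B_r}|Dh|^2$.\qed

\section{First variations}\label{s:var}

We keep Assumption \ref{a:local}. Let $G_0(x)$ be the restriction of $G(x,0)$ to the horizontal plane, and let $a=(\det G_0)^{1/2}G_0^{-1}$. For $y,y'\in\R^n$, let $\langle y,y'\rangle$ be the $G(x,0)$-product of the components of $(0,y)$ and $(0,y')$ which are $G$-orthogonal to that plane. Both $a$ and $\langle\cdot,\cdot\rangle$ are within $C\eps$ of the identity and have derivatives of size $O(\eps_1)$. At $\|S\|$-a.e.\ point define $P=(P_1,P_2)$ by
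\[
P_1^l=(dy^l\wedge dx^2)(\vec S),\qquad P_2^l=(dx^1\wedge dy^l)(\vec S),
\]
and set $|P|_a^2=a^{ij}\langle P_i,P_j\rangle$. Note that $|P|\le Cb$.

\begin{proposition}\label{p:var}
Let $\cE=(\eps_1m+\|\sR\|_0+m^{1+\delta})\,m$. For every function $\ph$ and vector field $Y$ supported in $B_2$, with $C^1$ norm at most $1$,
\begin{align}
\int\big(\langle y,y\rangle\dv Y+2\langle y,PY\rangle\big)\,d\|S\|&=O(\cE),\label{e:V0}\\
\int\big(\ph|P|_a^2+\langle y,Pa\nabla\ph\rangle\big)\,d\|S\|&=O(\cE),\label{e:V1}\\
\int\big(\tfrac12|P|_a^2\dv Y-a^{ij}\langle P_i,P_k\rangle\de_jY^k\big)\,d\|S\|&=O(\cE).\label{e:V2}
\end{align}
\end{proposition}

Let $J$ be the linearization of $\sR$ at $u$. In both divergence and non-divergence form, its coefficients are within $C\eps$ of those of $-\Delta$ in $C^\kappa$. Its bilinear form $\cJ$ is the second variation of $\cF$, so it is symmetric, and it is coercive on $W^{1,2}_0(B_2)$.

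\begin{proposition}\label{p:average}
If $\ph$ is supported in $B_2$ and $\|\ph\|_{C^2}\le1$, then
\begin{equation}\label{e:harm}
\Big|\int v\cdot\Delta\ph\Big|\le C(\eps m+\|\sR\|_0+m^{1+\delta}).
\end{equation}
If moreover $\|\sR\|_{C^\kappa}\le m$, there is $w$ with
\begin{equation}\label{e:fit}
Jw=-\sR\ \text{ in }B_2,\qquad\|w\|_{C^{2,\kappa}(B_1)}\le Cm,\qquad\|v-w\|_{L^1(B_2)}\le Cm^{1+\delta}.
\end{equation}
\end{proposition}

\subsection{Proof of Proposition \ref{p:var}}
Identity \eqref{e:V0} follows from $\de S=0$, tested with $\langle y,y\rangle(Y^1dx^2-Y^2dx^1)$, and from $1-\vec S\cdot\xi_0=b^2/2$.

For the other two identities, use the stationarity of \eqref{e:split} with $X=(0,\ph y)$ and $X=(Y,0)$. These fields are $C^1$ in the original chart, since $u\in C^2$. We obtain
\[
\int\big(D_\xi W(\vec S)[DX\cdot\vec S]+D_{(x,y)}W(\vec S)\cdot X+d\Theta(X\wedge\vec S)\big)\,d\|S\|=0,
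\]
where $DX$ acts on $2$-vectors as a derivation. By \eqref{e:W} and \eqref{e:dTheta}, for both fields the last two terms are bounded by
\[
C\big(\|\sR\|_0+\eps_1(|y|+b)\big)(|y|+b).
\]
By \eqref{e:tilt}, this integrates to $O(\cE)$.

Where $b\ge\frac12$, the first term and the integrands of \eqref{e:V1} and \eqref{e:V2} are all $O(b^3)$. Where $b<\frac12$, the tangent plane is the graph of a matrix $\tilde P=P+O(b^3)$. Taylor expansion gives
\[
W\big((e_1+\tilde P_1)\wedge(e_2+\tilde P_2)\big)=\tfrac12a^{ij}\langle\tilde P_i,\tilde P_j\rangle+O(|\tilde P|^3+|y||\tilde P|^2),
\]
and this expansion may be differentiated in $\tilde P$. The first field moves $\tilde P$ with velocity $\ph\tilde P+y\otimes\nabla\ph$. The second moves it with velocity $-\tilde P\,DY$ and dilates $dx$ at the rate $\dv Y$. So the first term equals the integrand of \eqref{e:V1}, respectively \eqref{e:V2}, up to $O(b^3+mb^2)$. By \eqref{e:tilt}, this error also integrates to $O(\cE)$.\qed

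\subsection{Proof of Proposition \ref{p:average}}
Let $\bar f=\etaa\circ f$. By \eqref{e:f}, $\|v-\bar f\|_{L^1(B_3)}\le Cm^{2+\delta}$. Test stationarity with $(0,\ph(x))$ and replace $S$ by $\bG_f$. This gives
\[
\sum_i\int\big(L_p\cdot D\ph+L_y\cdot\ph\big)(x,u+f_i,Du+Df_i)=O(m^{2+\delta})\|\ph\|_{C^1}.
\]
Since $L_p$ and $L_y$ are $C^{1,\eps_0}$, and $\|f\|_{W^{1,2}}\le Cm$, expanding at $(u,Du)$ yields
\begin{equation}\label{e:lin}
\Big|\cJ(\bar f,\ph)+\int\sR\cdot\ph\Big|\le Cm^{1+\delta}\|\ph\|_{C^1}
\end{equation}
for all $\ph\in C^1(\bar B_2)$ vanishing on $\de B_2$. This implies \eqref{e:harm}.

Let $w$ solve $Jw=-\sR$ with $w-\bar f\in W^{1,2}_0(B_2)$. The energy estimate and interior Schauder estimates give the $C^{2,\kappa}$ bound. Let $\ph\in W_0^{1,2}(B_2)$ solve $J\ph=(\bar f-w)/|\bar f-w|$, with right side $0$ where $\bar f=w$. The $W^{2,p}$ estimates give $\|\ph\|_{C^1}\le C$. By \eqref{e:lin}, $\int|\bar f-w|=\cJ(\bar f-w,\ph)\le Cm^{1+\delta}$.\qed

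\section{The Carleman inequality}\label{s:carleman}

We return to an end over $\gB_1$, and fix $\eta=\delta\gamma/20$.

\begin{proposition}\label{p:carleman}
There are $\eps_*>0$ and $K_0$ with the following property. Let $\tau\ge\gamma/2$ and $\Lambda=2+\tau$. Let $u$ be admissible, and suppose that, over $\gB_1$,
\[
\frac{|y|}{|x|}+|x||\sR(u)|\le\Lambda^{-K_0}|x|^\gamma,\qquad
|x|^2|\sR(u)|\le\varrho\,|x|^{1+\tau+\eta},\qquad
\int e^{2(1+\tau)t}|y|^2d\mu<\infty .
\]
Then
\begin{equation}\label{e:carleman}
\int e^{2(1+\tau-\eta-\eta\tau)t}|y|^2\,d\mu\le\Lambda^{K_0}\Big(\int_{t<1/\Lambda}|y|^2\,d\mu+\varrho^2\Big).
\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1: weight and covering.}
Set $\varpi(t)=(1+\tau)t+\tau(e^{-\eta t}-1)$. Then
\[
(1+\tau-\eta\tau)t\le\varpi\le(1+\tau)t,\qquad\Lambda/2\le\varpi'\le\Lambda,\qquad\varpi''=\eta^2\tau e^{-\eta t}.
\]
Let $\chi(t)$ be $0$ for $t\le1/(2\Lambda)$ and $1$ for $t\ge1/\Lambda$, with $|\chi^{(j)}|\le C\Lambda^j$. Put $\psi=\chi e^\varpi$, $\ph=\psi^2$ and $\Phi(t)=\int_0^t\ph$. Then $|\ph^{(j)}|\le C\Lambda^je^{2\varpi}$ for $j\le2$, and $\Phi\le e^{2\varpi}/\Lambda$.

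Cover $\{t\ge1/(2\Lambda)\}$ by disks $B_{\rho_i}(x_i)$ centered in it, with $\rho_i=|x_i|/(100\Lambda)$, so that the disks $B_{16\rho_i}(x_i)$ have bounded overlap. Take a subordinate partition of unity with $j$-th derivatives of size $O(\rho_i^{-j})$. Let $t_i=t(x_i)$, let $M_i$ be as in \eqref{e:M}, and let $N_i=\rho_i^2\sup_{B_{16\rho_i}(x_i)}|\sR(u)|$. By \eqref{e:sup},
\begin{equation}\label{e:Mi}
M_i^2\le C\Lambda^2\int_{\bC_{16\rho_i}(x_i)}|y|^2\,d\mu+CN_i^2 .
\end{equation}
In particular $\sum_ie^{2\varpi(t_i)}M_i^2<\infty$. By \eqref{e:tilt}, all sums and integrals below converge absolutely.

\medskip\noindent{\bf Step 2: the identity.}
The quantities $a$, $\langle\cdot,\cdot\rangle$ and $P$ are invariant under dilations, so they are defined globally. Put
\[
\nu=\nabla t\cdot a\nabla t,\qquad Y_0=a\nabla t/\nu,\qquad y'=PY_0,\qquad\tilde\mu=\nu\|S\| .
\]
If $a$ were the identity, we would have $\nu=|x|^{-2}$ and $Y_0=-x$. In general
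\begin{equation}\label{e:geom}
\big|\nu|x|^2-1\big|+|DY_0+{\rm Id}|+|x|^2|\dv(a\nabla t)|\le C\eps_*e^{-\gamma t}.
\end{equation}

Use \eqref{e:V0} with $Y=\ph'a\nabla t$, \eqref{e:V1} with $\ph$, and \eqref{e:V2} with $Y=\Phi Y_0$, summing over the partition of unity. In the dilated coordinates of the $i$-th disk, the three test objects are $\rho_i\ph'a\nabla t$, $\ph$ and $\Phi Y_0/\rho_i$. Each has $C^1$ norm at most $Ce^{2\varpi(t_i)}$. In \eqref{e:V2} the part $-{\rm Id}$ of $DY_0$ contributes nothing, because the dimension is two. By \eqref{e:scaling} and \eqref{e:geom} we obtain
\begin{align*}
\int\big(\ph''\langle y,y\rangle+2\ph'\langle y,y'\rangle\big)\,d\tilde\mu&=O({\rm Err}),\\
\int\ph|P|_a^2\,d\|S\|+\int\ph'\langle y,y'\rangle\,d\tilde\mu&=O({\rm Err}),\\
\int\ph|P|_a^2\,d\|S\|-2\int\ph\langle y',y'\rangle\,d\tilde\mu&=O({\rm Err}),
\end{align*}
where
\[
{\rm Err}=\sum_ie^{2\varpi(t_i)}\Big[\Big(\frac{\eps_*e^{-\gamma t_i}}\Lambda+\Big(\frac{M_i}{\rho_i}\Big)^\delta\Big)M_i^2+N_iM_i\Big].
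\]
Add half of the first line to the second, and subtract the third. Since $\ph=\psi^2$, the result is
\begin{equation}\label{e:square}
\int\Big(2\langle\psi y'+\psi'y,\psi y'+\psi'y\rangle+(\psi\psi''-\psi'^2)\langle y,y\rangle\Big)\,d\tilde\mu=O({\rm Err}).
\end{equation}

\medskip\noindent{\bf Step 3: absorption.}
We have $\psi\psi''-\psi'^2=\varpi''e^{2\varpi}$ for $t\ge1/\Lambda$, and $|\psi\psi''-\psi'^2|\le C\Lambda^2$ for $t\le1/\Lambda$. Let $I=\int e^{2\varpi-\eta t}|y|^2d\mu$. Dropping the square in \eqref{e:square} gives
\[
\eta^2\tau\,I\le C\,{\rm Err}+C\Lambda^2\int_{t<1/\Lambda}|y|^2\,d\mu .
\]
By hypothesis $M_i/\rho_i\le C\Lambda^{1-K_0}e^{-\gamma t_i}$. So, if $K_0$ is large in terms of $\eps_*$, we have $(M_i/\rho_i)^\delta\le\eps_*e^{-\eta t_i}/\Lambda$. Young's inequality for $N_iM_i$ and \eqref{e:Mi} then give
\[
{\rm Err}\le C\eps_*\Lambda\,I+C\eps_*^{-1}\Lambda\sum_ie^{2\varpi(t_i)+\eta t_i}N_i^2\le C\eps_*\Lambda\,I+C\eps_*^{-1}\Lambda^3\varrho^2 .
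\]
Since $\Lambda\le C\tau$, we can fix $\eps_*$, independently of $\tau$, so that the term containing $I$ is absorbed. This proves \eqref{e:carleman} for $K_0$ large.
\end{proof}

\section{Correction of the graph and proof of Theorem \ref{t:ref}}\label{s:ref}

We say that $u$ is \emph{$(\tau,m)$-accurate} if
\[
|y|\le m|x|^{1+\tau}\ \text{ on }\spt S\qquad\text{and}\qquad\big\||x|^2\sR(u)\big\|_{0,\tau}\le m .
\]
Rescaling by $e^s$ turns a $(\tau,m)$-accurate graph into a $(\tau,e^{-\tau s}m)$-accurate one, and does not increase $\|u\|_{2,\gamma}$. In this section $\Lambda=2+\tau\ge2$, so constant factors can be absorbed into powers $\Lambda^C$. The exponents $C$ never depend on $\tau$ or $m$.

\begin{lemma}\label{l:correct}
Let $\tau\ge\gamma$ and $\tau^+=(1+\delta)\tau$. Let $u$ be admissible and $(\tau,m)$-accurate, with $m\le\Lambda^{-C}$. After rescaling by $e^{1/\Lambda}$, there is $w$ such that
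\[
\|w\|_{2,\tau}+\big\||x|^2\sR(u+w)\big\|_{0,\tau^+}+\sup_{k\in\mathbb N}\,e^{(1+\tau^+)k}\int_{k<t<k+1}|v-w|\,dt\,d\theta\le\Lambda^Cm .
\]
\end{lemma}

\subsection{Proof of Lemma \ref{l:correct}}
Take the disks $B_{\rho_i}(x_i)$ and the partition of unity $\chi_i$ of Section \ref{s:carleman}. All norms below are computed after dilating the $i$-th disk to unit size. There Proposition \ref{p:average} applies with $m_i=\Lambda^Cm|x_i|^\tau$, and gives a function $w_i$ as in \eqref{e:fit}. Define $w=\sum_i\chi_iw_i$.

If two disks meet, then $J(w_i-w_j)=0$ on the intersection of their doubles. On that set $\|w_i-w_j\|_{L^1}\le Cm_i^{1+\delta}$, since both functions approximate $v$. Interior estimates give, on the $i$-th disk,
\[
\|w-w_i\|_{C^{2,\kappa}}\le Cm_i^{1+\delta},\qquad\|w\|_{C^{2,\kappa}}\le Cm_i,\qquad\|v-w\|_{L^1}\le Cm_i^{1+\delta}.
\]

For $0\le s\le1$, the coefficients of the linearizations of \eqref{e:R} at $u+sw$ and at $u$ differ by at most $Cm_i^\kappa$ in $C^\kappa$. For the terms containing $D\mathscr B$, this follows by interpolating between the bound $Cm_i^{\eps_0}$ in $C^0$ and the bound $C$ in $C^{\eps_0}$. For the other terms the difference is $O(m_i)$. Since $Jw_i=-\sR(u)$ and $\delta\le\kappa$,
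\[
\|\sR(u+w)\|_{C^\kappa}\le\|J(w-w_i)\|_{C^\kappa}+Cm_i^{1+\kappa}\le Cm_i^{1+\delta}.
\]
Undoing the dilations costs only powers of $\Lambda$, and gives the stated bounds on $\{t\ge1/\Lambda\}$.\qed

\subsection{Proof of Theorem \ref{t:ref}}
Let $\tau_j=\gamma(1+\delta/2)^j$, $\Lambda_j=2+\tau_j$ and $m_j=m_*\Lambda_j^{-A}$. We first choose $A$ large compared with $K_0$ and the exponents $C$ below. We then choose $m_*\le1$ so small that
\begin{equation}\label{e:summable}
\sum_j\Lambda_j^Cm_j\le\eps_* .
\end{equation}
By Definition \ref{d:end} and \eqref{e:small}, after an initial rescaling $u_0=0$ is $(\tau_0,m_0)$-accurate.

Suppose that, after further rescalings, we have a $(\tau_j,m_j)$-accurate graph $u_j$ with $\|u_j\|_{2,\gamma}\le\sum_{i<j}\Lambda_i^Cm_i$. Apply Lemma \ref{l:correct}, and flatten by $u=u_j+w$. Then $\|u\|_{2,\gamma}\le\sum_{i\le j}\Lambda_i^Cm_i$, so $u$ is admissible by \eqref{e:summable}. Moreover $|y|\le\Lambda_j^Cm_j|x|^{1+\tau_j}$. Put $\tau'=(1+3\delta/4)\tau_j$. If
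\[
\int e^{2(1+\tau')t}|y|^2\,d\mu=\infty,
\]
then \eqref{e:ref} holds with $\beta'=1+\tau'$ and $\beta=1+\tau_j^+$, and we are done.

Suppose instead that the integral is finite. By the choice of $\eta$,
\[
\tau'+\eta\le\tau_j^+,\qquad\tau'-\eta-\eta\tau'\ge\tau_{j+1}.
\]
Proposition \ref{p:carleman} applies with $\tau'$ and $\varrho=\Lambda_j^Cm_j$, and gives
\[
\int e^{2(1+\tau_{j+1})t}|y|^2\,d\mu\le\Lambda_j^Cm_j^2 .
\]
By \eqref{e:Mi} we get $|y|\le\Lambda_j^Cm_j|x|^{1+\tau_{j+1}}$ for $t\ge1/\Lambda_j$. For $t\le1/\Lambda_j$ this was already known. So $u$ is $(\tau_{j+1},\Lambda_j^Cm_j)$-accurate. Now rescale by $e^{s_j}$, where
\[
s_j=(C+A)\,\frac{\log\Lambda_j}{\tau_j}.
\]
Since $\Lambda_{j+1}\le\Lambda_j^2$, the rescaled graph $u_{j+1}$ is $(\tau_{j+1},m_{j+1})$-accurate.

Assume that the process never stops. As $\tau_j$ grows geometrically, $\sum_j(s_j+1/\Lambda_j)<\infty$. The total rescaling factor therefore has a finite limit. A subsequence of the $u_j$ converges in $C^2_{\rm loc}$ to some $u_\infty\in C^{2,\kappa}_{\rm loc}$. Since $m_j\to0$, we have $\sR(u_\infty)=0$, and the graph of $u_\infty$ contains the support of the rescaled end. Schauder theory gives $u_\infty\in C^{3,\eps_0}_{\rm loc}$, and the constancy theorem gives (I). This contradicts the hypothesis.\qed

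\section{Blow-up and proof of Theorem \ref{t:bu}}\label{s:bu}

Let $u$ satisfy \eqref{e:ref}; the constants of this section may depend on those in \eqref{e:ref}. For $k\in\mathbb N$ set
\[
\bh(k)=\Big(\int_{t>k}|y|^2\,d\mu\Big)^{1/2},\qquad\alpha=\liminf_{k\to\infty}\frac{-\log\bh(k)}k .
\]
Then $\bh(k)>0$ and $1+\gamma\le\alpha\le\beta'$. Fix $\beta_1\in\,]\alpha,\beta[$.

\subsection{Step 1: blow-ups}
Let $k_i\to\infty$ satisfy $\bh(k_i)\ge e^{-\beta_1k_i}$. Let $\ell\in\{1,\infty\}$, and suppose that $\bh(k_i-l)/\bh(k_i)$ is bounded in $i$ for each integer $l\le\ell$. Translate $t$ by $k_i$ and divide $y$ by $\bh(k_i)$.

By \eqref{e:ref}, on compact subsets of $\{t>-\ell\}$ both $|x|^2\sR(u)$ and the $L^1$ norm of $v$ are $o(\bh(k_i))$. By \eqref{e:sup}, the heights there are $O(\bh(k_i))$. We can thus apply Proposition \ref{p:compact} on small disks, with $m$ a multiple of $e^{k_i}\bh(k_i)\to0$. A subsequence converges, in the sense of that proposition, to a locally Dir-minimizing map $f$ on $\{t>-\ell\}$ with $\etaa\circ f=0$. We call $f$ a \emph{blow-up along $k_i$}.

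No mass is lost at $t=+\infty$. Indeed, Proposition \ref{p:carleman} with $\tau=\gamma/2$, applied after rescaling by $e^k$ for $k$ large, gives
\[
\int_{t>k}e^{2(t-k)}|y|^2\,d\mu\le C\bh(k)^2+Ce^{-2\beta k}.
\]
Put $H(t)=\int|f|^2d\theta$ and $I_s=\int_s^\infty H$. It follows that
\begin{equation}\label{e:Is}
I_s=\lim_i\frac{\bh(k_i+s)^2}{\bh(k_i)^2}\qquad\text{for integers }s>-\ell .
\end{equation}
In particular $I_0=1$. If $\ell=1$, we also have $I_{-1}\le\liminf_i\bh(k_i-1)^2/\bh(k_i)^2$.

\subsection{Step 2: homogeneous blow-ups}
By conformal invariance and a partition of unity, $f$ is stationary for inner and outer variations in the variables $(t,\theta)$. Outer variations give $H''=2\int|Df|^2d\theta$. Since $H$ is integrable at $+\infty$, the energy is also finite near $+\infty$. Inner variations show that $\int(|\de_tf|^2-|\de_\theta f|^2)\,d\theta$ is constant, so it vanishes. Hence
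\[
H'=2\int\sum_jf_j\cdot\de_tf_j\,d\theta,\qquad H''=4\int|\de_tf|^2\,d\theta,\qquad H'^2\le HH'' .
\]
Thus $\log H$ is convex where $H>0$. A convex function cannot tend to $-\infty$ at a finite point, so $H>0$ everywhere.

From $H(t)^2\le H(t-1)H(t+1)$ and the Cauchy--Schwarz inequality we get
\begin{equation}\label{e:three}
I_s^2\le I_{s-1}I_{s+1}.
\end{equation}
If equality holds, then $\log H$ is affine on $]s-1,\infty[$, with some slope $-2\lambda<0$. In that case $H'^2=HH''$ there. This forces $\de_tf_j=-\lambda f_j$ a.e., so $f$ is homogeneous of degree $\lambda$.

The singular set of a homogeneous $f$ is a union of rays. By (C) it is countable, hence empty. On the universal covering, $f$ therefore splits into homogeneous harmonic functions:
\begin{equation}\label{e:sheets}
f=\sum_{j=1}^{\bar J}Q_j\cur{f^j},\qquad f^j={\rm Re}\big(c_je^{\lambda(-t+i\theta)}\big),\quad c_j\in\mathbb C^n,
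\end{equation}
where $f^j$ and $f^{j'}$ are nowhere equal for $j\ne j'$. Since $f\not\equiv Q\cur0$ and $\etaa\circ f=0$, we have $\bar J\ge2$. The translation $\theta\mapsto\theta+2\pi q$ permutes the $f^j$, so each of them has period $2\pi q\,Q!$. In particular $\lambda\,q\,Q!$ is an integer.

\subsection{Step 3: all blow-ups have degree $\alpha$}
Let $\lambda>0$ be irrational. We claim that, for all large $k$,
\begin{equation}\label{e:propagate}
\bh(k)\ge e^{-\beta_1k}\ \text{ and }\ \bh(k)\ge e^{-\lambda}\bh(k-1)\quad\Longrightarrow\quad\bh(k+1)\ge e^{-\lambda}\bh(k).
\end{equation}
Otherwise there is a blow-up, with $\ell=1$, such that $I_{-1}\le e^{2\lambda}$, $I_0=1$ and $I_1\le e^{-2\lambda}$. Then \eqref{e:three} is an equality and $f$ has degree $\lambda$, contradicting Step 2.

Let $\lambda\in\,]\alpha,\beta_1[$ be irrational. The sequence $e^{\lambda k}\bh(k)$ is unbounded, so the hypothesis of \eqref{e:propagate} holds for some arbitrarily large $k$ with $e^{\lambda k}\bh(k)\ge1$. By induction the sequence is nondecreasing from that $k$ on. In particular $\bh(k)\ge e^{-\beta_1k}$ for all large $k$.

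If instead $\lambda<\alpha$, then $e^{\lambda k}\bh(k)\to0$. By \eqref{e:propagate} this sequence must be eventually decreasing. We conclude that
\begin{equation}\label{e:ratio}
\lim_{k\to\infty}\frac{\bh(k+1)}{\bh(k)}=e^{-\alpha}.
\end{equation}
So every sequence $k_i\to\infty$ has a subsequence with a blow-up on the whole cylinder, and $I_s=e^{-2\alpha s}$ for all integers $s$. All these blow-ups have the form \eqref{e:sheets} with $\lambda=\alpha$. We now lift $E$ to the covering of degree $q'=q\,Q!$, where their sheets are single-valued. The numbers $\bh(k)$ are left unchanged.

\subsection{Step 4: the sheets stay apart}
Choose a blow-up $f$, along a sequence $k_i$, for which the number $\bar J$ in \eqref{e:sheets} is maximal. Fix $d>0$ with $|f^j-f^{j'}|\ge5d$ on $\{-1\le t\le3\}$ whenever $j\ne j'$. Call $k$ \emph{good} if, over $\{-1\le t-k\le3\}$, the support of $S$ lies in the disjoint tubes
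\[
\big\{|y-\bh(k)f^j(t-k,\theta)|\le d\,\bh(k)\big\},\qquad j=1,\dots,\bar J,
\]
and the part of $S$ in the $j$-th tube projects with multiplicity $Q_j$. By Proposition \ref{p:compact}, $k_i$ is good for large $i$.

By \eqref{e:ratio}, for $k$ large the $j$-th tube at $k+1$ can meet only the $j$-th tube at $k$. The decompositions at consecutive good integers therefore agree where both are defined. If all large integers are good, they glue to a decomposition of $E$ into $\bar J\ge2$ ends with disjoint supports. This is (II).

Suppose, then, that infinitely many integers are not good. Let $k_i'\ge k_i$ be such that $k_i,\dots,k_i'$ are good and $k_i'+1$ is not. Passing to a subsequence, let $\tilde f$ be a blow-up along $k_i'$. It has sheets in each of the $\bar J$ tubes. By maximality it has exactly one in each, of multiplicity $Q_j$. Call it ${\rm Re}(\tilde c_je^{\alpha(-t+i\theta)})$. We show that $\tilde c_j=c_j$ for all $j$.

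Let $v_j$ be the average of the part of $S$ in the $j$-th tube, over $\{k_i-1<t<k_i'+3\}$. Let $\zeta=e^{\alpha(t-i\theta)}$, which is harmonic. Let $\chi$ be smooth, equal to $0$ for $t\le0$ and to $1$ for $t\ge1$. For $k_i\le k\le k_i'$ define the Wronskians
\[
A_j(k)=\int v_j\,(\de_t^2+\de_\theta^2)\big(\chi(t-k)\,\zeta\big)\,dt\,d\theta .
\]
The integrand is supported in $\{k\le t\le k+1\}$. Since $\int(\chi''+2\alpha\chi')\,dt=2\alpha$, we have
\begin{equation}\label{e:limits}
\frac{A_j(k_i)}{e^{\alpha k_i}\bh(k_i)}\to2\pi q'\alpha\,c_j,\qquad
\frac{A_j(k_i')}{e^{\alpha k_i'}\bh(k_i')}\to2\pi q'\alpha\,\tilde c_j .
\end{equation}

The difference $A_j(k)-A_j(k+1)$ is the integral of $v_j$ against the Laplacian of $(\chi(t-k)-\chi(t-k-1))\zeta$, which has compact support. The part of $S$ in the $j$-th tube is itself a flattened piece of $T$, so \eqref{e:harm} applies to it. We use it on finitely many disks of radius comparable to $e^{-k}$, with $m=Ce^k\bh(k)\le Ce^{-\gamma k}$ and $\eps\le Ce^{-\gamma k}$. Recall also that $e^{-\beta k}\le e^{-(\beta-\beta_1)k}\bh(k)$. With $\delta_3=\min\{\gamma\delta,\beta-\beta_1\}$ we obtain
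\[
|A_j(k)-A_j(k+1)|\le Ce^{-\delta_3k}e^{\alpha k}\bh(k).
\]
By \eqref{e:ratio} the right side is eventually decreasing at a geometric rate. Summing,
\[
|A_j(k_i')-A_j(k_i)|\le Ce^{-\delta_3k_i}e^{\alpha k_i}\bh(k_i).
\]
Neither $(c_j)_j$ nor $(\tilde c_j)_j$ is zero. Comparing with \eqref{e:limits}, we see that $(\tilde c_j)_j$ is a positive multiple of $(c_j)_j$. Both blow-ups have $I_0=1$, so $\tilde f=f$.

By \eqref{e:ratio} and homogeneity, the blow-up along $k_i'+1$ is then also $f$. Hence $k_i'+1$ is good for large $i$, which is a contradiction. This proves Theorem \ref{t:bu}, and with it Theorems \ref{t:ind} and \ref{t:main}.\qed

\end{document}
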